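\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemm}[coro]{Lemma}
\newtheorem{prop}[coro]{Proposition}
\newtheorem{defi}[coro]{Definition}
\newtheorem{ques}{Question}

\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Super exponential growth of periodic points\\ is not shy in the $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A set of maps is called shy if some probability measure gives zero mass to all of its translates, and prevalent if its complement is shy. We show that for every sequence $(a_n)$ and every $d\ge2$, the $C^1$ diffeomorphisms of $\T^d$ with at least $a_n$ points of period $n$ for infinitely many $n$ do not form a shy set. Hence the prevalence version of Arnold's problem on the growth of periodic points has a negative answer in class $C^1$, and the H\"older assumption in the estimate of Kaloshin and Hunt cannot be removed. For $d\ge3$ the lower bound can be imposed at every large even period. We also show that it cannot be imposed at all periods: along the primes, the growth is at most exponential for a prevalent $C^1$ diffeomorphism.
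\end{abstract}

\section{Introduction}

\subsection{Backgrounds}

Artin and Mazur \cite{AM} proved that, for a dense set of maps of a compact manifold, the number of isolated periodic points grows at most exponentially with the period. This property is not Baire generic. Kaloshin \cite{Ka} showed that arbitrarily fast growth is locally generic in class $C^r$, $2\le r<\infty$. Bonatti, D\'iaz and Fisher \cite{BDF} obtained the corresponding result in class $C^1$; see also \cite{AST}. Li and Shinohara \cite{LS} constructed a locally dense set of $C^1$ diffeomorphisms for which the growth is super exponential along \emph{all} large periods, a property they call super exponential divergence.

Arnold \cite[Problem 1992-13]{Ar} asked for a proof that the exponential bound nevertheless holds with probability one. The problem has two standard readings.

The first concerns almost every member of a generic finite-parameter family. It was answered negatively by Berger \cite{Be} in every finite smoothness, and by Asaoka \cite{As} for smooth area-preserving maps. See \cite{MT} for recent work on such families.

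The second concerns prevalence. Kaloshin \cite[Problem 1]{Ka} asked whether the Artin--Mazur property is prevalent. Working with the notion of \cite{HSY}, Kaloshin and Hunt \cite{KH1,KH2} obtained the bound $\exp(Cn^{1+\delta})$, for every $\delta>0$, for prevalent diffeomorphisms of class $C^{1+\rho}$, $\rho>0$. The examples of \cite{Be} do not bear on this reading, since the perturbations used there depend on the parameter. To our knowledge, no result in either direction was known in class $C^1$. In this paper we settle that case.

Let us fix the terminology. We write $\Per_n(f)$ for the set of points of least period $n$, and ``period'' always means least period. A point $z\in\Per_n(f)$ is \emph{nondegenerate} if $\det(I-Df^n(z))\ne0$. It is then isolated among the fixed points of $f^n$. The Banach space $C^1(\T^d,\R^d)$ acts on $C^1(\T^d,\T^d)$ by addition. Following \cite{Ch,HSY}, a Borel set $\mathcal A$ of maps is \emph{shy} if there is a Borel probability measure $\nu$ on $C^1(\T^d,\R^d)$ such that
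\[
\nu\{\xi : f+\xi\in\mathcal A\}=0\quad\text{for every }f .
\]
A property is \emph{prevalent} in $\Diff^1(\T^d)$ if the diffeomorphisms without it lie in a shy set.

\begin{theo}\label{t:main}
Let $(a_n)$ be any sequence of positive integers.
\begin{itemize}
\item[(1)] Let $d\ge2$. The set of $f\in\Diff^1(\T^d)$ which have only nondegenerate periodic points, have infinitely many sinks, and satisfy $\#\Per_n(f)\ge a_n$ for infinitely many $n$, is not shy.
\item[(2)] Let $d\ge3$. The set of $f\in\Diff^1(\T^d)$ which have only nondegenerate periodic points and satisfy $\#\Per_{2n}(f)\ge a_n$ for every large $n$, is not shy.
\end{itemize}
\end{theo}

Thus no upper bound on the number of periodic points, exponential or otherwise, is prevalent in class $C^1$, whichever measure is used. Part (1) also shows that finiteness of the number of sinks is not prevalent for $C^1$ diffeomorphisms of $\T^2$. For that question in higher regularity, see \cite{GK} and the discussion in \cite{BCP}.

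\subsection{Results}

The torus serves only to give a meaning to shyness. The constructions are local, and we state them on any closed manifold $M$ of dimension $d$. Fix a chart identifying an open subset of $M$ with a large ball of $\R^d$. If $M=\T^d$, we take it to be a homothety of the flat coordinates. Our perturbations $\varphi$ are small $C^1$ maps into $\R^d$, supported in boxes which the diffeomorphisms $g$ under consideration send into the chart. So the sum $g+\varphi$ makes sense.

\begin{theo}\label{t:even}
Let $d\ge3$. There is a non-empty open set $\mathcal U\subset\Diff^1(M)$ with the following property. For every sequence $(a_n)$ and every Borel probability measure $\mu$ on $\mathcal U$, there is an arbitrarily $C^1$-small $\varphi$ such that, for $\mu$-almost every $g$,
\[
\#\Per_{2n}(g+\varphi)\ge a_n\quad\text{for every large }n .
\]
\end{theo}

The point is that a single $\varphi$ works for almost every $g$. The next result includes surfaces.

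\begin{theo}\label{t:id}
Let $d\ge2$ and $\beta>0$. There is a non-empty open set $\mathcal U\subset\Diff^1(M)$ with the following property. For every sequence $(a_n)$ and every Borel probability measure $\mu$ on $\mathcal U$, there is $\varphi$ such that, with $\mu$-probability at least $1-\beta$, the diffeomorphism $g+\varphi$ has infinitely many sinks and satisfies $\#\Per_n(g+\varphi)\ge a_n$ for infinitely many $n$.
\end{theo}

The restriction on the periods in Theorem~\ref{t:even} is not a defect of the proof. We call a compact invariant set \emph{strongly partially hyperbolic} if it has a dominated splitting $E^s\oplus E^c\oplus E^u$ with $E^s$ uniformly contracted, $E^u$ uniformly expanded and $\dim E^c=1$.

\begin{theo}\label{t:upper}
For a prevalent $f\in\Diff^1(\T^d)$, every periodic point is nondegenerate, and there is $C>0$ such that the following hold.
\begin{itemize}
\item[(1)] $\#\Per_n(f)\le e^{Cn}$ for every large prime $n$.
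\item[(2)] If $K$ is strongly partially hyperbolic, then $\#(\Per_n(f)\cap K)\le e^{Cn}$ for every large odd $n$. If $Df$ preserves an orientation of $E^c$ over $K$, this holds for every large $n$.
\end{itemize}
\end{theo}

So super exponential divergence is shy, while divergence along the even periods is not.

Let us describe the strategy. The plan of the proof of Theorem~\ref{t:even} comes from \cite{LS}. By balancing the time spent contracting and expanding the center direction, one finds orbits with a weak center exponent for \emph{every} large period. One then multiplies them by a convergent sequence of $C^1$-small perturbations. In \cite{LS} each perturbation is fitted to a known orbit of a known map. Here we do not know where the orbits are, and the first moment estimate of Section~\ref{s:upper} rules out turning one orbit into very many of the same period.

We therefore double the period. We use a perturbation whose slope, observed at finer and finer scales around a typical point, performs a random walk. If an orbit of period $n$ has a multiplier near $-1$, an orbit of period $2n$ appears each time the walk carries this multiplier across $-1$. A walk with small steps can cross a level as often as we wish while staying in a small interval. This is where the $C^1$ topology is used.

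Several ingredients are classical. The model in Section~\ref{s:weak} is a blender in the sense of \cite{BD1}, and the control of Birkhoff sums along its orbits is in the spirit of \cite{BBD}. Functions whose slopes form a stopped martingale are familiar from the theory of laminates, see for instance \cite{MS}. The change of index at a period doubling is the one used in \cite{MY}. The repeated creation of orbits with derivative near the identity in Section~\ref{s:id} is a random version of an idea of \cite{BD2}.

Our results say nothing about Arnold's problem in class $C^r$, $r>1$. We also leave the following open.

\begin{ques}
Is arbitrarily fast growth prevalent in some non-empty open subset of $\Diff^1(\T^3)$?
\end{ques}

The paper is organized as follows. In Section~\ref{s:prel} we introduce random perturbations, state three propositions, and deduce Theorem~\ref{t:even} from them. We also derive Theorem~\ref{t:main} from the other theorems. The propositions are proved in Sections~\ref{s:weak} and~\ref{s:pert}. Theorem~\ref{t:id} is proved in Section~\ref{s:id}, and Theorem~\ref{t:upper} in Section~\ref{s:upper}.

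\section{Preliminaries and Strategies}\label{s:prel}

\subsection{Random perturbations}

Let $V$ be a closed box in the chart.

\begin{defi}
A \emph{noise of size $\eps$} is a translation invariant Borel probability measure on the set of $\Z^d$-periodic $C^1$ maps $\Psi:\R^d\to\R^d$ with $\|\Psi\|\le1$ and $\|D\Psi\|\le\eps$.
\end{defi}

Given a noise and a small $\delta>0$, take a grid of cubes of side $\delta^{1/4}$, shifted uniformly at random. For each cube $Q\subset V$, choose a smooth function $\chi_Q:Q\to[0,1]$ which vanishes near $\partial Q$, equals $1$ at distance at least $\delta^{1/2}$ from $\partial Q$, and satisfies $\|D\chi_Q\|=O(\delta^{-1/2})$. Let the $\Psi_Q$ be independent samples of the noise, and put
\[
\varphi_\delta(z)=\delta\sum_{Q\subset V}\chi_Q(z)\,\Psi_Q(z/\delta).
\]
For small $\delta$, every outcome satisfies $\|\varphi_\delta\|\le\delta$ and $\|D\varphi_\delta\|\le2\eps$.

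Let $(z_m)_{m\in\Z/n}$ be an orbit of $g$ of period $n$ in the interior of $V$, and put $A_m=Dg(z_m)$. Its \emph{rescaled system} is the $n$-tuple of maps
\[
u\mapsto\delta^{-1}\big((g+\varphi_\delta)(z_m+\delta u)-z_{m+1}\big),\qquad \|u\|\le\delta^{-1/4}.
\]
Its \emph{limit system} is the random $n$-tuple
\[
u\mapsto A_mu+\Psi_m(u),\qquad u\in\R^d,
\]
where the $\Psi_m$ are independent samples of the noise. The composition of the $n$ maps, starting from $m=0$, is the \emph{return map}.

For small $\delta$, an orbit of period $q$ of the rescaled return map gives an orbit of period $qn$ of $g+\varphi_\delta$. Distinct orbits of $g$ give distinct orbits in this way. We say that a tuple has a property \emph{stably} if, for some $R$, the property holds for all tuples sufficiently $C^1$-close to it on the ball of radius $R$.

\begin{lemm}\label{l:blow}
Consider $N$ distinct periodic orbits of $g$ in the interior of $V$. Suppose that each of their limit systems stably has a given property with probability at least $p$. Let $X_\delta$ be the number of these orbits whose rescaled system stably has the property. Then, for every $k$,
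\[
\liminf_{\delta\to0}\PP(X_\delta\ge k)\ge\PP(B_{N,p}\ge k),
\]
where $B_{N,p}$ is a binomial random variable.
\end{lemm}

\begin{proof}
With probability tending to one, the points of these orbits lie in distinct cubes $Q\subset V$, at distance at least $2\delta^{1/2}$ from the boundaries. Condition on such a grid. The maps $\Psi_Q(z_m/\delta+\cdot)$ attached to these points are independent samples of the noise, by translation invariance. So the rescaled systems have the law of independent limit systems plus the deterministic errors
\[
\delta^{-1}\big(g(z_m+\delta u)-z_{m+1}\big)-A_mu .
\]
These errors tend to zero in $C^1$ on bounded sets. Fatou's lemma gives the conclusion.
\end{proof}

The next lemma selects one outcome that works for most $g$.

\begin{lemm}\label{l:select}
Let $\mu$ be a Borel probability measure on maps, $\mathcal A$ a Borel set, $\mathcal O$ a $C^1$-open set, and $\beta>0$. Suppose that, for some noise of size $\eps$,
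\[
\liminf_{\delta\to0}\PP(g+\varphi_\delta\in\mathcal O)\ge1-\beta\quad\text{for every }g\in\mathcal A .
\]
Then there is an arbitrarily $C^0$-small $\varphi$, supported in $V$, with $\|D\varphi\|\le2\eps$ and
\[
\mu\{g\in\mathcal A: g+\varphi\notin\mathcal O\}\le2\beta .
\]
\end{lemm}

\begin{proof}
By Fatou's lemma, $\int_{\mathcal A}\PP(g+\varphi_\delta\notin\mathcal O)\,d\mu(g)<2\beta$ for small $\delta$. By Fubini's theorem, some outcome $\varphi$ of $\varphi_\delta$ is as required.
\end{proof}

Let $\mathcal P(n,J)$ be the set of $g\in\Diff^1(M)$ such that every map sufficiently $C^0$-close to $g$ has at least $J$ orbits of period $n$. It is open, and the required closeness is uniform on its compact subsets. Recall also that Borel probability measures on $\Diff^1(M)$ are inner regular.

\subsection{Main perturbation results}

Let $e$ be the first basis vector of $\R^d$ and $\ell$ the first coordinate, so that $e\ell$ is a matrix of rank one. For a periodic orbit as above and $s\in\R^n$, put
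\[
P(s)=(A_{n-1}+s_{n-1}e\ell)\cdots(A_0+s_0e\ell).
\]
The functions $\det(I\pm P(s))$ are affine in each $s_m$. For $s\in\R$ we write $P_s=P(s,0,\dots,0)$.

\begin{defi}
The point $z_0$ is \emph{$\eps$-critical} if $\det(I-P_s)\ne0$ for $|s|\le2\eps$, and $\det(I+P_s)$ has opposite signs at $s=\eps/2$ and $s=-\eps/2$.

The orbit is \emph{$\eps$-weak} if the following hold for $s\in[-3\eps,3\eps]^n$:
\begin{itemize}
\item $P(s)$ has a simple negative eigenvalue $\Lambda(s)$ depending smoothly on $s$, and its other eigenvalues are off the unit circle;
\item $1/2<\big|\partial_{s_m}\log|\Lambda(s)|\big|<2$ for every $m$;
\item $\big|\log|\Lambda(0)|\big|<\eps n/100$.
\end{itemize}
\end{defi}

Both kinds of orbits are nondegenerate and persist under $C^1$-small perturbations.

\begin{prop}\label{p:tune}
For $0<\eps\le1$ there is a noise of size $\eps$ with the following property. The limit system of any $\eps$-weak orbit of period $n$ has, with probability at least $12^{-n}$, an $n$-periodic solution which is $\eps$-critical.
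\end{prop}

\begin{prop}\label{p:double}
For $0<\eps\le1$ and $J\ge1$ there is a noise of size $\eps$ with the following property. For any $\eps$-critical point of period $n$, with probability at least $2^{-n-2}$, the return map $H$ of the limit system satisfies both conditions below.
\begin{itemize}
\item On some ball, every continuous map sufficiently $C^0$-close to $H$ has at least $J$ orbits of period two.
\item $DH(u)\in\{P_s:|s|\le\eps\}$ for every $u$.
\end{itemize}
\end{prop}

It is essential that this probability does not depend on $J$. By Lemma~\ref{l:blow}, if $g$ has $N$ orbits of period $n$ in the interior of $V$, each containing an $\eps$-critical point, then
\begin{equation}\label{e:double}
\liminf_{\delta\to0}\PP\big(g+\varphi_\delta\in\mathcal P(2n,J)\big)\ge1-(1-2^{-n-2})^N .
\end{equation}

\subsection{Weak orbits of every large period}

\begin{prop}\label{p:weak}
Let $d\ge3$. There are a non-empty open set $\mathcal U'\subset\Diff^1(M)$, two disjoint boxes $V^0,V^1$ and $\eps_0>0$ with the following property. For $g\in\mathcal U'$, $0<\eps\le\eps_0$ and every large $n$, the interior of each box contains at least $50^n$ orbits of period $n$ which are $\eps$-weak.
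\end{prop}

How large $n$ must be depends on $\eps$ and on the restriction of $g$ to the box.

\subsection{Proofs of Theorems~\ref{t:even} and~\ref{t:main}}

\begin{proof}[Proof of Theorem~\ref{t:even}]
Take an open set $\mathcal U\subset\mathcal U'$ so small that $g+\varphi\in\mathcal U'$ for all $g\in\mathcal U$ and all $\varphi$ below a fixed $C^1$ size. Choose positive numbers $\eps_i\le\eps_0$ with arbitrarily small sum, and put $V_i=V^{i\bmod2}$.

We construct perturbations $\varphi_i$ supported in $V_i$, and write $g_i=g+\varphi_1+\dots+\varphi_i$, $g_0=g$. We also construct increasing integers $N_i\ge i+20$ such that the following event has $\mu$-probability at least $1-2^{-i}$:
\begin{itemize}
\item[$(W_i)$] for every $n\ge N_i$, the map $g_{i-1}$ has at least $50^n$ orbits of period $n$ in the interior of $V_i$ which are $\eps_i$-weak.
\end{itemize}
Proposition~\ref{p:weak} gives $N_1$. Suppose that $\varphi_1,\dots,\varphi_{i-1}$ and $N_i$ are chosen. Whatever $\varphi_i$ will be, we have $g_i=g_{i-1}$ on $V_{i+1}$. So Proposition~\ref{p:weak} allows us to choose $N_{i+1}$ \emph{before} $\varphi_i$. This is the reason for using two boxes. Stage $i$ treats the finitely many periods $n\in[N_i,N_{i+1})$.

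First, use the noise of Proposition~\ref{p:tune} with $\eps=\eps_i$. For $n\ge20$ we have $(50/12)^n\ge2\cdot4^n$. Chebyshev's inequality then gives
\[
\PP\big(B_{50^n,12^{-n}}<4^n\big)\le2\cdot4^{-n},
\]
and the sum of these numbers over $n\ge N_i$ is less than $2^{-i}$. We apply Lemma~\ref{l:blow} for each $n$, and then Lemma~\ref{l:select} to the law of $g_{i-1}$. We obtain $\varphi_i'$ such that, outside a set of measure $3\cdot2^{-i}$, the map $g_{i-1}+\varphi_i'$ has at least $4^n$ orbits of period $n$ with an $\eps_i$-critical point in the interior of $V_i$, for all $n\in[N_i,N_{i+1})$.

Next, use the noise of Proposition~\ref{p:double} with $\eps=\eps_i$ and $J=\max_{n<N_{i+1}}a_n$. We have
\[
\sum_{n\ge N_i}(1-2^{-n-2})^{4^n}<2^{-i}.
\]
By \eqref{e:double} and Lemma~\ref{l:select}, there is $\varphi_i''$ such that, with $\varphi_i=\varphi_i'+\varphi_i''$,
\[
g_i\in\bigcap_{N_i\le n<N_{i+1}}\mathcal P(2n,a_n)
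\]
outside a set of measure $5\cdot2^{-i}$. Choose a compact set $\mathcal K_i$ of such $g$ with $\mu(\mathcal K_i)\ge1-6\cdot2^{-i}$. There is $\tau_i>0$ such that, for $g\in\mathcal K_i$, these lower bounds survive any further perturbation of $C^0$ size at most $\tau_i$. We require all the later perturbations to have total $C^0$ size at most $\tau_i$, as Lemma~\ref{l:select} permits.

Since $\|D\varphi_i\|\le4\eps_i$, the series $\varphi=\sum_i\varphi_i$ converges in $C^1$ and is as small as we wish. By the Borel--Cantelli lemma, almost every $g$ belongs to $\mathcal K_i$ for all large $i$. For such $g$ we have $\#\Per_{2n}(g+\varphi)\ge a_n$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\mathcal A$ be one of the two sets, with the nondegeneracy condition omitted. It is Borel. The union of two shy sets is shy, as one sees by convolving the two measures. So, by the first assertion of Theorem~\ref{t:upper}, it suffices to show that $\mathcal A$ is not shy.

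Let $\nu$ be a Borel probability measure on $C^1(\T^d,\R^d)$, and let $\xi_0$ be in its support. Let $\mathcal U$ be given by Theorem~\ref{t:id} with $\beta=1/2$ in case (1), and by Theorem~\ref{t:even} in case (2). Take $f_0\in\mathcal U$, and let $\mu$ be the law of $f_0+\xi-\xi_0$ conditioned on lying in $\mathcal U$. The theorem provides $\varphi$ such that $f=f_0-\xi_0+\varphi$ satisfies $\nu\{\xi:f+\xi\in\mathcal A\}>0$.
\end{proof}

\section{Creation of weak periodic orbits}\label{s:weak}

In this section we prove Proposition~\ref{p:weak}. The greedy choice in STEP~2 adapts the one in \cite{LS}. Since a $C^1$ map need not have bounded distortion, we make the choice on long blocks.

\begin{proof}[Proof of Proposition~\ref{p:weak}]
\underline{STEP 1} We construct the open set. Write $z=(c,x,y)\in\R\times\R^{d-2}\times\R$, so that $\ell(z)=c$. Put $V=[-3,3]\times[-1,1]^{d-2}\times[-1,1]$. We use $402$ symbols $i$, each with an affine map $\gamma_i$ of $\R$:
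\begin{itemize}
\item two symbols $o$ and $*$, with $\gamma_o(c)=2c/3$ and $\gamma_*(c)=-2c/3$;
\item $100$ symbols with $\gamma_i(c)=\kappa c+b$, for each $\kappa\in\{2/3,3/2\}$ and $b\in\{-1,1\}$.
\end{itemize}
Choose distinct points $x_i\in(-1/2,1/2)^{d-2}$, distinct points $y_i\in(-1/2,1/2)$, and a small $\lambda>0$. On the slab $S_i=V\cap\{|y-y_i|\le2\lambda\}$ put
\[
f_0(c,x,y)=\big(\gamma_i(c),\ x_i+\lambda x,\ \pm(y-y_i)/\lambda\big),
\]
with the minus sign only for $i=*$. We place two distant copies $V^0,V^1$ of this picture in the chart. The maps are orientation preserving embeddings of disjoint boxes with disjoint images. By the disc theorem they extend to a diffeomorphism $f_0$ of $M$. Let $\mathcal U'$ be a small $C^1$-neighbourhood of $f_0$. From now on we work in one box.

By the cone criterion, the maximal invariant set $K_g$ of $g\in\mathcal U'$ in $\bigcup S_i$ is strongly partially hyperbolic, with a splitting close to the coordinate splitting. For small $\eps_0$, the same holds for the matrices $A_m+s_me\ell$, $|s_m|\le3\eps_0$, along any periodic orbit in $K_g$. Let $\Lambda(s)$ be the center eigenvalue of $P(s)$. It is simple, and it is negative if the orbit visits $S_*$ exactly once per period.

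Let $e_m$ span the center line of this cocycle, and let $\ell_m$ annihilate the other two subspaces. Normalize them to be close to $e$ and $\ell$. Then
\[
\partial_{s_m}\log|\Lambda|=\frac{\ell_{m+1}(e)\,\ell(e_m)}{\ell_{m+1}\big((A_m+s_me\ell)e_m\big)},
\]
whose modulus is close to $2/3$ or $3/2$. So, with $\chi=\eps/100$, it remains to find $50^n$ orbits of period $n$ which visit $S_*$ once and satisfy $\big|\log|\Lambda(0)|\big|<\chi n$.

\medskip
\underline{STEP 2} We construct homoclinic orbits with a weak center exponent. A \emph{vertical curve} is a graph in $V$ over $y\in[-1,1]$, with Lipschitz constant at most $1/100$, on which $|c|\le3/2$. Let $\Gamma$ be one, and let $c_0$ be its center coordinate at $y=0$. Call $i$ \emph{admissible} for $\Gamma$ if $i\in\{o,*\}$ or $bc_0\le0$. In that case $|\gamma_i(c_0)|\le5/4$, so $g(\Gamma\cap S_i)$ contains a vertical curve. For each of the two slopes $\kappa$ there are at least $100$ admissible symbols.

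Let $Z$ be the fixed point of $g$ in $S_o$, and let $\Gamma_0$ be its local unstable manifold, which is a vertical curve. For every word $w$ which is admissible step by step starting from $\Gamma_0$, there is a unique point of $\Gamma_0$ whose orbit follows $w$ and then stays in $S_o$. This orbit is homoclinic to $Z$, and it approaches $Z$ at both ends at a rate independent of $w$.

The function $\phi=\log\|Dg|_{E^c}\|$ is continuous on $K_g$. It lies in $[0.3,0.6]$ on the slabs of slope $3/2$, and in $[-0.6,-0.3]$ on the others. If two words agree up to time $m$, their orbits lie on the same vertical curves up to that time. At time $m-j$ they are therefore at distance at most $3\cdot2^{-j}$. By uniform continuity we can fix $L$ such that the sums of $\phi$ along the two orbits, over the $L$ steps preceding time $m$, always differ by less than $\chi L/10$.

We consider words made of the symbol $*$ followed by blocks of length $L$. The blocks do not contain $o$ or $*$, and the slope $\kappa$ is constant in each block. Let $\sigma_j$ be the sum of $\phi$ over the $j$-th block, along the orbit of the word that ends with this block. Put
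\[
D_j=\sigma_1+\dots+\sigma_j+j\chi L/2,\qquad D_0=0.
\]
We use $\kappa=3/2$ in the next block if $D_j<0$, and $\kappa=2/3$ otherwise. Then $D_{j+1}-D_j$ is positive in the first case and negative in the second, and its modulus is at most $L$. Hence $|D_j|\le L$ for all $j$. There are at least $100^{jL}$ such words with $j$ blocks.

Along the orbit of any of these words, the sum $\Sigma$ of $\phi$ over $t$ consecutive steps inside the word satisfies
\begin{equation}\label{e:sum}
|\Sigma+\chi t/2|\le\chi t/10+10L .
\end{equation}

\medskip
\underline{STEP 3} We close these orbits. Outside the word we have $\phi\le-0.3$. Together with \eqref{e:sum}, this shows that $E^c$ is uniformly contracted on the closure of the union of all these homoclinic orbits. So this closure is a hyperbolic set.

We apply the Anosov closing lemma \cite[Theorem 6.4.15]{KaH}: a periodic pseudo-orbit in a hyperbolic set with sufficiently small jumps is shadowed, as closely as we wish, by a periodic orbit. Take $L_1$ large. Every large $n$ can be written as
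\[
n=L_1+(1+jL)+L_2,\qquad L_1\le L_2<L_1+L .
\]
For a word $w$ with $j$ blocks, the orbit segment with itinerary $o^{L_1}wo^{L_2}$ begins and ends near $Z$. It is shadowed by a periodic orbit in the interior of $V$ with the same itinerary, along which $\phi$ differs by less than $\chi/10$ at each step.

The symbol $*$ occurs once. So the period is exactly $n$, and different words give different orbits. By \eqref{e:sum},
\[
\big|\log|\Lambda(0)|\big|\le0.7\chi n+O(1)<\chi n
\]
for large $n$. Finally, $100^{jL}\ge50^n$ for large $n$.
\end{proof}

\section{Proof of the perturbation results}\label{s:pert}

Both propositions use noises of the following form. Given a $1$-periodic smooth function $W$, the \emph{noise of $W$} is $\Psi=0$ with probability $1/2$, and otherwise $\Psi(u)=W(\ell u+\theta)e$ with $\theta$ uniform in $\R/\Z$.

\subsection{Distribution of the phases}

The periodic solution of the limit system moves with the noise. The first lemma shows that it still meets every part of $W$ with a definite probability.

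\begin{lemm}\label{l:phase}
Let $|W'|\le\eps$ and $1\le k\le n$. Suppose that $\det(I-P(s))\ne0$ whenever $|s_m|\le2\eps$ for $m<k$ and $s_m=0$ for $m\ge k$. Then, for every $\theta\in\T^k$, the system
\[
u_{m+1}=\begin{cases}A_mu_m+W(\ell u_m+\theta_m)e&(0\le m<k),\\ A_mu_m&(k\le m<n)\end{cases}
\]
has a unique $n$-periodic solution. If $\theta$ is uniformly distributed, then the phases $\psi=(\ell u_m+\theta_m)_{m<k}\in\T^k$ of this solution have a density bounded below by $2^{-k}$.
\end{lemm}

\begin{proof}
The difference of two periodic solutions is a periodic solution of a linear system with matrices $A_m+s_me\ell$, where the $s_m$ are secant slopes of $W$. So it vanishes.

Let $\mathcal L$ be the operator $(\mathcal Lu)_m=u_{m+1}-A_mu_m$ on $(\R^d)^{\Z/n}$. Its determinant is $\pm\det(I-P(0))\neq0$. Let $\mathcal E$ send $t\in\R^k$ to the sequence $(t_me)$, completed by zeros, and let $\mathcal Fu=(\ell u_m)_{m<k}$. A periodic solution with phases $\psi$ is $u=\mathcal L^{-1}\mathcal EW(\psi)$, where $W$ acts on each coordinate. It solves the system for
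\[
\theta=\psi-\mathcal F\mathcal L^{-1}\mathcal EW(\psi).
\]
By uniqueness, this map $\psi\mapsto\theta$ of $\T^k$ is injective. Put $s_m=W'(\psi_m)$ and $S=\mathrm{diag}(s_m)$. The Jacobian of the map is
\[
\det(I-\mathcal F\mathcal L^{-1}\mathcal ES)=\frac{\det(\mathcal L-\mathcal ES\mathcal F)}{\det\mathcal L}=\frac{\det(I-P(s))}{\det(I-P(0))}.
\]
An affine function without zeros on $[-2\eps,2\eps]$ is, on $[-\eps,\eps]$, at least half as large as at $0$. Applying this to one variable at a time, we see that the Jacobian is at least $2^{-k}$. Hence $\psi\mapsto\theta$ is a diffeomorphism of $\T^k$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p:tune}}

\begin{proof}
Put $\eps_1=\eps/20$. Take $W$ with $|W|\le1$ and $|W'|\le\eps_1$, such that $W'=\eps_1$ on an interval of length $1/3$ and $W'=-\eps_1$ on another one. We use the noise of $W$.

Consider an $\eps$-weak orbit, and start from $s=0$. As long as $\big|\log|\Lambda(s)|\big|>2\eps_1$, set the next coordinate among $s_0,s_1,\dots$ equal to $\pm\eps_1$, choosing the sign that decreases this quantity. Each step decreases it by an amount between $\eps_1/2$ and $2\eps_1$. Since $n\eps_1/2>\eps n/100$, the process stops after $k\le n$ steps, at some $s$ with
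\[
\big|\log|\Lambda(s)|\big|\le\eps/10 .
\]

Adding $\pm\eps/2$ to $s_0$ changes $\log|\Lambda|$ by at least $\eps/4$, in opposite directions for the two signs. So $1+\Lambda$ has opposite signs at these two values. The other eigenvalues stay off the unit circle, so $\det(I+P)$ has opposite signs too. Moreover $\det(I-P)\ne0$ on $[-3\eps,3\eps]^n$. Thus a periodic solution with derivatives $A_m+s_me\ell$ is $\eps$-critical.

With probability $2^{-n}$, the maps $\Psi_m$ are non-zero exactly for $m<k$. Given this, Lemma~\ref{l:phase} shows that $W'(\psi_m)=s_m$ for all $m<k$ with probability at least $6^{-k}$. The product is at least $12^{-n}$.
\end{proof}

\subsection{A function with oscillating slopes}

\begin{lemm}\label{l:walk}
For $0<\eps\le1$ and $J\ge1$ there is a smooth $1$-periodic function $W$, with $|W|\le1$ and $|W'|\le\eps$, having the following property. For every $s_*\in[-\eps/2,\eps/2]$, the set of $\psi\in\R/\Z$ satisfying the next condition has measure at least $1/2$.
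\begin{itemize}
\item[$(O)$] There are $r_0>r_1>\dots>r_J>0$ such that the secant slope of $W$ on every closed interval of length $r_i$ containing $\psi$ is larger than $s_*$ for even $i$, and smaller than $s_*$ for odd $i$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $N$ be a large integer and $h=\eps/N$. Consider the simple random walk $(S_j)$ with step $h$, started at $0$ and stopped at $\pm\eps$. Let $\bar s\in h\Z$ be a point nearest to $s_*$. The walk reaches $\bar s+h$ before stopping with probability at least $2/3-O(1/N)$. From either of the points $\bar s\pm h$, it reaches the other before stopping with probability $1-O(1/N)$.

We can therefore fix $N$, and then $m$, independently of $s_*$, so that the following has probability at least $0.55$: there are times $j_0<\dots<j_J\le m$ with
\[
S_{j_i}=\bar s+(-1)^ih .
\]
These values lie alternately above and below $s_*$, at distance at least $h/2$ from it.

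Let $R$ be a large even integer. Divide $\R/\Z$ into intervals of length $R^{-j}$, which we call intervals of generation $j$. Let $\rho_j$ be $1$ on the left half and $-1$ on the right half of each of them. The $\rho_j$, $j\ge1$, are independent signs under Lebesgue measure. We realize the walk as functions on $\R/\Z$, by $S_0=0$ and
\[
S_j=S_{j-1}+h\rho_j\,\mathbf 1_{\{|S_{j-1}|<\eps\}} .
\]
Put $W_0(t)=\int_0^tS_m$. This function is periodic and $\eps$-Lipschitz.

The function $S_j$ is constant on the halves of the intervals of generation $j$. The difference $S_m-S_j$ is bounded by $2\eps$ and has mean zero on each interval of generation $j+1$. Suppose that, for every $1\le j\le m$, the point $\psi$ is at distance more than $R^{-j-1/2}$ from the endpoints of those halves. This excludes a set of measure at most $4mR^{-1/2}$. Then, for $0\le j\le m$, the secant slope of $W_0$ on any interval of length $R^{-j-1/2}$ containing $\psi$ is within $4\eps R^{-1/2}$ of $S_j(\psi)$.

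Choose $R$ with $4mR^{-1/2}<0.05$ and $4\eps R^{-1/2}<h/4$. Let $W$ be a mollification of $W_0$, so close to it that these secant slopes change by less than $h/4$. Then $(O)$ holds with $r_i=R^{-j_i-1/2}$ on a set of measure at least $1/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:double}}

\begin{proof}
We use the noise of the function $W$ of Lemma~\ref{l:walk}. With probability $2^{-n}$, only $\Psi_0$ is non-zero. The return map is then
\[
H(u)=Pu+W(\ell u+\theta)v,\qquad P=P_0,\quad v=A_{n-1}\cdots A_1e .
\]
Since $P_s=P+sv\ell$, the assertion about $DH$ is clear.

The affine function $\det(I+P_s)$ has a single zero $s_*$, and $|s_*|<\eps/2$. By Lemma~\ref{l:phase} with $k=1$, the map $H$ has a unique fixed point, and its phase $\psi$ satisfies $(O)$ with conditional probability at least $1/4$. Assume that it does. Moving the origin to the fixed point, we have
\[
H(u)=Pu+\Theta(\ell u)v,\qquad\Theta(t)=W(\psi+t)-W(\psi).
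\]

We study the zeros of $F(u,u')=(H(u)-u',\,H(u')-u)$. With $t=\ell u$ and $t'=\ell u'$, the equation $F=0$ is equivalent to
\begin{align}
(I-P)(u+u')&=(\Theta(t)+\Theta(t'))\,v,\label{e:plus}\\
(I+P)(u-u')&=-(\Theta(t)-\Theta(t'))\,v.\label{e:minus}
\end{align}
Put $\alpha=\ell(I-P)^{-1}v$. Then $\det(I-P_s)=(1-s\alpha)\det(I-P)$, so criticality gives $|\alpha|\eps<1/2$. The function $t-\alpha\Theta(t)$ is therefore increasing, and it vanishes at $0$. By \eqref{e:plus} it takes opposite values at $t$ and $t'$. Hence $0$ lies between $t$ and $t'$.

If $t\ne t'$, then \eqref{e:minus} reads $(I+P_\sigma)(u-u')=0$, where $\sigma$ is the secant slope of $\Theta$ between $t$ and $t'$. Hence $\sigma=s_*$. By $(O)$, there is no zero of $F$ with $|t-t'|=r_i$.

Fix $i$, put $\sigma_i=(-1)^i\eps/2$, and replace $\Theta$ by
\[
\Theta_\tau(t)=(1-\tau)\Theta(t)+\tau\sigma_it,\qquad0\le\tau\le1 .
\]
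This function is $\eps$-Lipschitz and vanishes at $0$. Its secant slopes on intervals of length $r_i$ containing $0$ lie on the same side of $s_*$ as $\sigma_i$. So the argument above shows that no zero with $|t-t'|=r_i$ appears during the homotopy.

The zeros with $|t-t'|\le r_0$ stay bounded. Indeed, they satisfy $|t|,|t'|\le r_0$, so \eqref{e:plus} bounds $u+u'$. Also \eqref{e:minus} bounds $(I+P_{\eps/2})(u-u')$, and $I+P_{\eps/2}$ is invertible. Let $B$ be an open ball of $\R^{2d}$ containing all these zeros, for all $i$ and $\tau$.

At $\tau=1$ the map $F$ is linear. So the Brouwer degree of $F$ on $B\cap\{|t-t'|<r_i\}$ is the sign of
\[
\det(P_{\sigma_i}-I)\,\det(P_{\sigma_i}+I).
\]
The first factor has constant sign, and the second alternates with $i$. Therefore $F$ has degree $\pm2$ on each of the $J$ sets
\[
B\cap\{r_{i+1}<|t-t'|<r_i\},\qquad0\le i<J .
\]
These degrees are unchanged by a $C^0$-small perturbation of $H$. Each set thus contains a pair $(u,u')$ forming an orbit of period two. The orbits are distinct, since the values of $|t-t'|$ are.
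\end{proof}

\section{Diffeomorphisms close to the identity}\label{s:id}

In this section we prove Theorem~\ref{t:id}. We no longer have a robust supply of weak orbits. Instead, the many orbits created at one stage serve as independent trials for the next stage.

All maps in this section satisfy $\|Dg-I\|\le1/10$ on a fixed box $V$, and all periodic orbits lie in its interior. For $0<\eps<1/100$, put
\[
T_\eps=\mathrm{diag}(-1,\,-1-\eps,\,1+\eps,\dots,1+\eps).
\]

\begin{lemm}\label{l:T}
There is $\kappa=\kappa(\eps)>0$ with the following property. If $z$ has period $n$ and $\|Dg^n(z)-T_\eps\|<\kappa$, then $z$ is $\eps$-critical, and $\|P_{s'}P_s-I\|<10\eps$ for $|s|,|s'|\le\eps$.
\end{lemm}

\begin{proof}
We have $P_s=Dg^n(z)(I+sw\ell)$, where $w=Dg(z)^{-1}e$ satisfies $\|w-e\|\le1/9$. If $Dg^n(z)=T_\eps$, then
\begin{align*}
\det(I+P_s)&=s\,\ell(w)\,\eps(2+\eps)^{d-2},\\
\det(I-P_s)&=(2+s\,\ell(w))(2+\eps)(-\eps)^{d-2},
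\end{align*}
and $\|P_{s'}P_s-I\|\le5\eps$. The conclusions are open conditions, and $w$ ranges over a compact set.
\end{proof}

We take $\kappa$ so small that no matrix within $\kappa$ of $T_\eps$ has the eigenvalue $1$.

\begin{lemm}\label{l:pattern}
There is a constant $C_1$, depending only on $d$, with the following property. Let $0<\eps<\eta<1/100$ and $q=\lceil1/\eta\rceil$. There are a noise of size $C_1\eta$ and a number $p>0$ such that, if $z$ has period $n$ and $\|Dg^n(z)-I\|\le\eta$, then with probability at least $2^{-n}p$ the return map $H$ of the limit system has
\begin{itemize}
\item a fixed point at which $\|DH\|<1-\eta/2$, and
\item a point of period $q$ at which $\|DH^q-T_\eps\|<\kappa(\eps)$.
\end{itemize}
\end{lemm}

\begin{proof}
Let the noise be $0$ with probability $1/2$. Otherwise, let it follow a translation invariant law with full support, in the $C^1$ topology, among the periodic maps with $\|\Psi\|\le1$ and $\|D\Psi\|\le C_1\eta$. If $\Psi_1=\dots=\Psi_{n-1}=0$, then
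\[
H(u)=A\big(u+G^{-1}\Psi_0(u)\big),\qquad A=Dg^n(z),\quad G=Dg(z).
\]
The two required properties are open in $(A,G,\Psi_0)$. Hence their conditional probability is lower semicontinuous in $(A,G)$, which ranges over a compact set. So it suffices to find one suitable $\Psi_0$ for each $(A,G)$.

Let $R_\omega$ be the rotation by $\omega$ in the first two coordinates, and let $D=\mathrm{diag}(1,1+\eps,\dots,1+\eps)$. Put
\[
T_j=R_{\pi j/q}D^{j/q},\qquad B_j=T_{j+1}T_j^{-1}.
\]
Then $\|B_j-I\|=O(1/q)$ and $B_{q-1}\cdots B_0=T_\eps$.

Start from the linear map $A$. Using a cut-off function, change it near $0$ so that it equals $R_{2\pi/q}$ on a small ball. In this ball take an orbit $(u_j)$ of period $q$. With further cut-offs on disjoint balls, change the map into $(1-\eta)R_{2\pi/q}$ near $0$, and into $u\mapsto u_{j+1}+B_j(u-u_j)$ near $u_j$.

Each step interpolates between two affine maps that agree at the center of the ball and whose derivatives differ by $O(\eta)$. So the resulting map $H$ satisfies $\|DH-A\|=O(\eta)$, with a constant depending only on $d$. We take for $\Psi_0$ the periodic extension of $GA^{-1}(H-A)$.
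\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:id}]
We first choose the constants. Put $C_2=4C_1+2$ and $n_0=1$. Take $\eta_0$ so small that perturbations of the identity of size $(C_2+1)\eta_0$ are diffeomorphisms with $\|Dg-I\|\le1/10$ on $V$. For $i\ge1$ put
\[
q_i=\lceil1/\eta_{i-1}\rceil,\qquad n_i=2q_in_{i-1}.
\]
Choose $\eta_i\le\eta_{i-1}/2$ so small that changing each factor by at most $C_2\eta_i$, in a product of $n_{i-1}$ matrices of norm at most $2$, changes the product by less than $\eta_{i-1}/8$. Put $\eps_i=\eta_i/10$ and $\beta_i=2^{-i}\beta/6$. Let $p_i$ be given by Lemma~\ref{l:pattern} for $(\eps_i,\eta_{i-1})$.

Only now do we choose the numbers of orbits. Take $N_i'\ge1$, and then $N_{i-1}$, such that
\[
(1-2^{-q_in_{i-1}-2})^{N_i'}<\beta_i,\qquad
\PP\big(B_{N_{i-1},\,2^{-n_{i-1}}p_i}<N_i'\big)<\beta_i .
\]
For $i\ge1$ we also require $N_i\ge a_{n_i}$. Note that $N_0$ does not depend on $(a_n)$.

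Let $\mathcal I_i$ be the $C^1$-interior of the set of maps with at least $N_i$ orbits of period $n_i$, each containing a point where $\|Dg^{n_i}-I\|<\eta_i$. Take $f_0$, much closer than $\eta_0$ to the identity, with $N_0$ nondegenerate fixed points in the interior of $V$. Let $\mathcal U\subset\mathcal I_0$ be a small neighbourhood of $f_0$.

We construct perturbations $\varphi_i',\varphi_i''$, and write $g_i=g_{i-1}+\varphi_i'+\varphi_i''$, $g_0=g$. At each step we discard a set of maps $g$ of small measure. Suppose that $g_{i-1}\in\mathcal I_{i-1}$ for all $g$ not yet discarded.

Apply Lemmas~\ref{l:pattern}, \ref{l:blow} and~\ref{l:select}. They give $\varphi_i'$ with $\|D\varphi_i'\|\le2C_1\eta_{i-1}$ such that, after discarding measure $2\beta_i$, the map $g'=g_{i-1}+\varphi_i'$ has
\begin{itemize}
\item[(a)] a point of period $n_{i-1}$ where $\|D(g')^{n_{i-1}}\|<1-\eta_{i-1}/2$;
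\item[(b)] at least $N_i'$ orbits of period $q_in_{i-1}$, each containing a point where the derivative of the return map is within $\kappa(\eps_i)$ of $T_{\eps_i}$.
\end{itemize}
By Lemma~\ref{l:T}, the points in (b) are $\eps_i$-critical. Apply Proposition~\ref{p:double} with $\eps=\eps_i$ and $J=N_i$. For a successful outcome we have $\|DH(u')DH(u)-I\|<\eta_i$ for all $u,u'$, again by Lemma~\ref{l:T}. So Lemmas~\ref{l:blow} and~\ref{l:select} give $\varphi_i''$ with $\|D\varphi_i''\|\le\eta_i$ such that, after discarding measure $2\beta_i$,
\[
g_i\in\mathcal I_i\cap\mathcal P(n_i,N_i).
\]

It remains to protect what has been created. The derivatives of all the perturbations that follow $\varphi_i'$ add up to at most $C_2\eta_i$. Suppose that their total $C^0$ size is small enough. Then, by the choice of $\eta_i$, the $n_{i-1}$-th iterate remains a contraction of a small ball around the point in (a). So a sink of period $n_{i-1}$ survives. Likewise, the $N_i$ orbits of period $n_i$ survive if the perturbations following $\varphi_i''$ are small enough in $C^0$.

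In both cases the required smallness is locally uniform in $g$. We make it uniform by passing to a compact set, once after choosing $\varphi_i'$ and once after choosing $\varphi_i''$. Each time we discard measure at most $\beta_i$. We then impose this smallness on all later perturbations.

The series $\varphi=\sum_i(\varphi_i'+\varphi_i'')$ converges in $C^1$, and the total discarded measure is at most $\sum_i6\beta_i=\beta$. For every remaining $g$ and every $i\ge1$, the map $g+\varphi$ has a sink of period $n_{i-1}$ and at least $a_{n_i}$ points of period $n_i$.
\end{proof}

\section{On the prevalent non-divergence}\label{s:upper}

In this section we prove Theorem~\ref{t:upper}. As in \cite{KH2}, we separate the orbits according to their close returns. For orbits without very close returns, a first moment estimate suffices.

\begin{proof}[Proof of Theorem~\ref{t:upper}]
For each closed dyadic cube $Q\subset\T^d$ of side $2^{-j}$, $j\ge3$, let $z_Q$ be its center. Take a smooth function $\zeta_Q$ which equals $1$ near $Q$, is supported in the interior of the concentric cube $2Q$, and satisfies $\|D\zeta_Q\|=O(2^j)$. Let $\nu$ be the law of
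\[
\xi(z)=\sum_{j\ge3}\ \sum_{\text{side}(Q)=2^{-j}}4^{-j}\zeta_Q(z)\,b_Q+\sum_{\text{side}(Q)=1/8}\zeta_Q(z)\,B_Q(z-z_Q).
\]
Here the vectors $b_Q$ and the matrices $B_Q$ have independent entries, uniform in $[-1/2,1/2]$. The series converges in $C^1$, uniformly over all outcomes. Fix $f$, put $g=f+\xi$, and let $L\ge2$ be an integer bounding the Lipschitz constants of all outcomes.

\medskip
\emph{Nondegeneracy and counting.} Fix $n$ and a cube $Q$ of side $2^{-j}$. Condition on all variables except $b_Q$, and let $g_0$ be the map with $b_Q=0$. Let $z\in Q\cap\Per_n(g)$ be a point whose orbit has no other point in $2Q$. Then $w=g(z)$ satisfies
\[
z=g_0^{n-1}(w),\qquad w-g_0^n(w)=4^{-j}b_Q,\qquad Dg_0^n(w)=Dg^n(w).
\]
The map $\mathrm{id}-g_0^n$ is a $C^1$ self-map of $\T^d$. By Sard's theorem, $4^{-j}b_Q$ is almost surely a regular value, so all such $z$ are nondegenerate. Every periodic point is of this form for some $Q$. This proves the first assertion.

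By the area formula, the expected number of such $z$ is at most $4^{jd}(1+L^n)^d$. Call an orbit of period $n$ \emph{separated} if its points are at mutual distances greater than $(2L)^{-n}$. Take the least $j\ge3$ for which $2Q$ has diameter at most $(2L)^{-n}$, and sum over the $2^{jd}$ cubes. The expected number of points on separated orbits of period $n$ is then at most $e^{C'n}$ for some $C'$. By Markov's inequality and the Borel--Cantelli lemma, almost surely this number is at most $e^{(C'+1)n}$ for all large $n$.

\medskip
\emph{Fixed points.} On a cube $Q$ of side $1/8$, write $g=g_1+4^{-3}b_Q+B_Q(z-z_Q)$, and condition on $g_1$. The pairs $(z,B)$ for which $Dg_1(z)+B$ has an eigenvalue of modulus one form a null set, by Fubini's theorem. The map
\[
(z,B)\mapsto\big(z-g_1(z)-B(z-z_Q),\,B\big)
\]
is $C^1$ between spaces of equal dimension, so the image of this set is null. Hence almost surely all fixed points of $g$ are hyperbolic.

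The properties obtained so far, with $L$ and $C'$ allowed to be any integers, define a Borel set, which is prevalent. It remains to show that for a diffeomorphism $g$ in this set, the orbits counted in (1) and (2) are separated when $n$ is large.

\medskip
\emph{Orbits which are not separated.} Let $(z_m)$ be such an orbit, of period $n$. For some $0<k<n$, two points $z_m$ and $z_{m+k}$ are $(2L)^{-n}$-close. Iterating, we see that $z_m$ and $z_{m+k}$ are $2^{-n}$-close for every $m$. Put $h=\gcd(k,n)<n$. Then each \emph{cluster} $\{z_{m+lh}:l\in\Z\}$ has diameter at most $n2^{-n}$.

If $n$ is prime, then $h=1$, and the whole orbit has diameter at most $n2^{-n}$. If this happened for infinitely many primes, these orbits would accumulate on a fixed point. But a hyperbolic fixed point has a neighbourhood containing no other periodic orbit. This proves (1).

Now suppose that the orbit lies in a strongly partially hyperbolic set $K$, and that $n$ is large. The small non-zero vectors $v_m=z_{m+h}-z_m$ satisfy $v_{m+1}=\bar A_mv_m$, where $\bar A_m$ is the average of $Dg$ over the segment from $z_m$ to $z_{m+h}$. The cocycle $(\bar A_m)$ is close to $(Dg(z_m))$. So it has a strongly partially hyperbolic splitting close to that of $K$. Since $(v_m)$ is periodic, its stable and unstable components vanish. Thus $v_m$ is almost parallel to $E^c(z_m)$.

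Orient $E^c$ coherently on each of the $h$ clusters. Then $Dg$ acts on $E^c$ with one and the same sign at all points of a cluster. Let $\sigma=\pm1$ be the product of these $h$ signs. Each of the vectors $v_0,v_h,\dots,v_{n-h}$ has the orientation of the preceding one multiplied by $\sigma$, cyclically. These vectors add up to zero, so they cannot all have the same orientation. Hence $\sigma=-1$ and $n/h$ is even. This is impossible if $n$ is odd, or if $Dg$ preserves an orientation of $E^c$. This proves (2).
\end{proof}

\end{document}
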